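\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Sm}{\mathfrak{S}_{m}}

\renewcommand{\subsection}[1]%
{\refstepcounter{subsection}%
{\par\medskip\noindent\bf\thesubsection.~~}}

\begin{document}

\title[Slices and rationality for large modules]%
{Slices and rationality of the field of invariants for large modules of a simple algebraic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

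\begin{abstract}
We prove that, for all but finitely many faithful modules of $\SL_{n}$ without trivial summand, the field of invariant rational functions is purely transcendental. The same holds for $\Sp_{2n}$, $\SO_{2n+1}$, $\SO_{4n}$ ($n\geqslant 2$) and $G_{2}$. For any simple group, stable rationality implies rationality for all large self-dual modules. We also prove that the moduli space of hypersurfaces of degree $d$ in $\PP^{n-1}$ is rational whenever $d$ is prime to $n$ and $d\geqslant 8n+22$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}\label{definition}
We work over an algebraically closed field $\Bbbk$ of characteristic zero. Groups are linear algebraic, and modules are rational and finite-dimensional. An extension of $\Bbbk$ is {\it rational} if it is purely transcendental, and {\it stably rational} if it becomes so after adjoining finitely many indeterminates.

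Let $V$ be a module for a group $G$. By a {\bf slice} we mean a locally closed irreducible subvariety $S$ of $V$ such that $G.S$ is dense and each orbit in $G.S$ meets $S$ transversally in one point. Restriction then identifies the field of invariants $\Bbbk(V)^{G}$ with $\Bbbk(S)$.

Tauvel and Yu \cite{TY} constructed slices which are open in an affine subspace for the coadjoint action of certain biparabolic algebras. They deduced that the field of invariants is rational, and noted that this deduction applies to any module. For coadjoint actions, the rationality of this field is the subject of Dixmier's fourth problem, surveyed in \cite{Ooms}. Through semi-direct products (see \ref{coadjoint}), that problem contains the classical rationality problem for generically free modules, which we consider here.

\subsection{}\label{history}
Let $G$ be a simple algebraic group, that is, a connected group whose Lie algebra $\mathfrak{g}$ is simple. If $V$ is generically free, then up to adjoining indeterminates the field $\Bbbk(V)^{G}$ depends only on $G$. It is stably rational for $\SL_{n}$, $\Sp_{2n}$, $\SO_{n}$ and $G_{2}$, see \cite{CTS,BBB}. The difficulty is to do without the indeterminates.

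\begin{question}\label{question}
If $\Bbbk(V)^{G}$ is stably rational, is it rational? Is $\Bbbk(\PP(V))^{G}$ rational?
\end{question}

For $\SL_{2}$, the answer is positive by work of Katsylo and Bogomolov \cite{Kat1,BK}. In rank two, much effort has gone into the single series of ternary forms. Building on \cite{SB,Kat2}, B\"ohning and Graf von Bothmer \cite{BB1} proved with the help of a computer that the moduli space of plane curves of large degree is rational, and \cite{BBK} left fifteen degrees undecided. Further modules of $\SL_{3}$ and of $\SL_{2}\times\SL_{2}$ are treated in \cite{BB2,Ma}. In arbitrary rank, \cite{BBB} bounds the number of indeterminates which have to be adjoined. We refer to \cite{Dol} for the older results. As far as we know, there is no simple group of rank at least two for which the question had been answered for almost all faithful modules.

Katsylo \cite{Kat3} conjectured more precisely that two generically free modules of the same dimension are equivariantly birational. There are counterexamples for finite groups \cite{RY}.

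\subsection{}\label{summary}
We prove the following results.
\begin{itemize}
\item[(i)] Let $G$ be $\SL_{n}$, or any simple group of type $B_{l}$, $C_{l}$, $D_{2l}$, $E_{7}$, $E_{8}$, $F_{4}$ or $G_{2}$. Then Question \ref{question} has a positive answer for all but finitely many faithful modules without trivial summand, and Katsylo's conjecture holds in all large dimensions. For the other simple groups, the same is true of self-dual modules (Theorem \ref{result} and its corollaries).
\item[(ii)] The moduli space of hypersurfaces of degree $d$ in $\PP^{n-1}$ is rational if $d$ is prime to $n$ and $d\geqslant 8n+22$. So is the moduli space of plane curves of degree $20$, $23$, $26$ or $32$, which are four of the degrees left in \cite{BBK} (Theorem \ref{hypersurfaces}).
\end{itemize}

For $\SL_{n}$, we pull back a slice from a small module by a covariant. If the covariant has degree one in sufficiently many variables, the resulting slice is a rational variety. This is Shepherd-Barron's method of covariants \cite{SB}, also used in \cite{BB1}. Our contribution is to show that such covariants exist for every large highest weight. We view them as functions on a product of flag varieties, where the required linearity amounts to vanishing along the diagonals, and this can be imposed at will. For self-dual modules we use quadratic covariants, as has been done for binary forms (see \cite{BK,Dol}), together with the theorem of Tsen and Lang.

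\subsection{}\label{basics}
We denote by $Z$ the centre of $G$, and set $\overline{G}=G/Z$. We fix a Borel subgroup $B$ and a maximal torus in $B$. For a dominant weight $\lambda$, let $V_{\lambda}$ be the corresponding simple module and $v_{\lambda}$ a highest weight vector. A {\it covariant} is an equivariant polynomial map between modules. If $V$ is faithful, $\Bbbk^{*}G$ is the subgroup of $\GL(V)$ generated by $G$ and the homotheties. Its field of invariants is $\Bbbk(\PP(V))^{G}$.

We write $X\sim_{H}Y$ if there is an $H$-equivariant birational map between $X$ and $Y$. The action on $\Af^{r}$ is always trivial. An {\it affine bundle} over an $H$-variety is an equivariant torsor under an equivariant vector bundle. We shall use the following standard facts, for which we refer to \cite{CTS} and, for the last one, to \cite{Lang,Nagata}.
\begin{itemize}
\item[(F1)] Let $H$ act generically freely on an irreducible variety $X$, and let $L$ be an $H$-module. The equivariant rational maps from $X$ to $L$ form a vector space of dimension $\dim L$ over $\Bbbk(X)^{H}$. At a general point of $X$, their values fill $L$.
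\item[(F2)] (No-name lemma.) Under the same hypothesis, an affine bundle $Y$ of rank $r$ over $X$ satisfies $Y\sim_{H}X\times\Af^{r}$.
\item[(F3)] If moreover $H$ is $\SL_{n}$, or an extension of $\Bbbk^{*}$ by $\SL_{n}$, there is a subvariety $\Sigma$ of $X$ such that $H\times\Sigma\to X$ is an open immersion.
\item[(F4)] A connected group is a rational variety. So is the quotient of a vector space by a finite abelian linear group.
\item[(F5)] (Tsen--Lang.) Over a field of transcendence degree $\tau$ over $\Bbbk$, any $q$ quadratic forms in more than $2^{\tau}q$ variables have a non-trivial common zero.
\end{itemize}
Both (F1) and (F2) follow by descent from the fact that a dense open subset of $X$ is a principal $H$-bundle.

\section{Covariants which are affine along a subspace}

\subsection{}\label{functions}
In this section, $G=\SL_{n}$. Let $\phi:V\to W$ be a homogeneous covariant and $\Lambda$ a vector subspace of $V$. We call the pair $(\phi,\Lambda)$ {\it admissible} if the following conditions hold.
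\begin{itemize}
\item[$(\mathrm{A}_{1})$] For all $v\in V$ and $\ell\in\Lambda$, we have $\phi(v+\ell)=\phi(v)+d_{v}\phi(\ell)$.
\item[$(\mathrm{A}_{2})$] For some $v\in V$, we have $d_{v}\phi(\Lambda)=W$.
\end{itemize}

Let $m$ be a positive integer. We say that a function $F$ on $G^{m}$ has {\it weight} $\lambda$ if
$$
F(g_{1}b_{1},\dots,g_{m}b_{m})=\lambda(b_{1})\cdots\lambda(b_{m})F(g_{1},\dots,g_{m})
$$
for all $b_{i}\in B$. By the Borel--Weil theorem, the regular functions of weight $\lambda$ are the functions $\Phi(g_{1}v_{\lambda},\dots,g_{m}v_{\lambda})$, where $\Phi$ is a uniquely determined $m$-linear form on $V_{\lambda}$. Let $\mathcal{I}_{\lambda}$ be the space of those which are invariant under the symmetric group $\Sm$ and under simultaneous left translation by $G$. Then $\mathcal{I}_{\lambda}\mathcal{I}_{\mu}\subset\mathcal{I}_{\lambda+\mu}$.

Let $\omega$ be a fundamental weight, $P$ the stabilizer of the line $\Bbbk v_{\omega}$, and $X=G/P$ the corresponding Grassmannian. The elements of $\mathcal{I}_{k\omega}$ are the invariant sections of $\mathcal{O}(k,\dots,k)$ on $X^{m}$.

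\begin{lemma}\label{configurations}
Suppose that $m>2n^{2}$.
\begin{itemize}
\item[a)] The group $\overline{G}\times\Sm$ acts generically freely on $X^{m}$.
\item[b)] Let $\Delta$ be a $G$-stable divisor of $X^{m}$, or the diagonal $\{x_{1}=x_{2}\}$. Then for some $k>0$, a non-zero element of $\mathcal{I}_{k\omega}$ vanishes on $\Delta$.
\end{itemize}
\end{lemma}
\begin{proof}
a) Consider the fixed points of $(g,\sigma)$, where $g\neq 1$. A fixed point of $\sigma$ forces one coordinate to lie in the proper closed subset $X^{g}$, and in a cycle of length $l\geqslant 2$, one coordinate determines the $l-1$ others. So the fixed locus has codimension at least $m/2>\dim G$, and the union of these loci is not dense. If $g=1$ and $\sigma\neq 1$, a fixed point has two equal coordinates.

b) A $G$-stable divisor is the zero set of a section of some $\mathcal{O}(k_{1},\dots,k_{m})$. This section is invariant because $G$ has no non-trivial character. The product of its images under $\Sm$ has the required properties.

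It remains to find a $G$-stable divisor containing the diagonal. As $\dim X^{m-1}>\dim G$, there is a non-constant invariant rational function on $X^{m-1}$, and we may assume that it depends on the first variable. Write it as $a/b$, where $a$ and $b$ are invariant sections of a line bundle. For $x_{1},x_{2}\in X$ and $y\in X^{m-2}$, the expression
$$
a(x_{1},y)\,b(x_{2},y)-a(x_{2},y)\,b(x_{1},y)
$$
defines a non-zero invariant section on $X^{m}$ which vanishes when $x_{1}=x_{2}$.
\end{proof}

\subsection{}
The next lemma is the key to the case of $\SL_{n}$.

\begin{lemma}\label{key}
Let $W$ be the space of $n\times n$ matrices, on which $G$ acts by left multiplication, and let $V'$ be a $G$-module. For all but finitely many dominant weights $\lambda$ such that $V=V_{\lambda}\oplus V'$ is faithful, there is an admissible pair $(\phi,\Lambda)$ with $\phi:V\to W$, $\Lambda\subset V_{\lambda}$ and $\dim\Lambda=n^{2}$.
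\end{lemma}
\begin{proof}
Set $D=n^{2}$. We may fix the character $\zeta$ by which $Z$ acts on $V_{\lambda}$. Write $V'=V'_{1}\oplus\cdots\oplus V'_{l}$, where $V'_{i}$ is simple with central character $\zeta_{i}$. Since $V$ is faithful, $\zeta,\zeta_{1},\dots,\zeta_{l}$ generate the character group of $Z$. So we can fix positive integers $m>2n^{2}$ and $m_{1},\dots,m_{l}$ such that $Z$ acts on $W$ by $m\zeta+\sum m_{i}\zeta_{i}$. Set
$$
N=\bigotimes_{i}S^{m_{i}}V'_{i}\ ,\quad \nu(v')=\bigotimes_{i}(v'_{i})^{m_{i}}\in N\quad\hbox{for } v'=(v'_{i})\in V'.
$$
If $V'=0$, then $N=\Bbbk$ and $\nu=1$.

{\bf Step 1.} We first translate admissibility into conditions on a function. Let $\omega$ be a fundamental weight, $\alpha$ the corresponding simple root, and $Y$ a root vector for $-\alpha$. Let $\partial$ be the derivation on $G^{m}$ defined by the flow $g_{1}\mapsto g_{1}\exp(tY)$. Let us say that $\lambda$ is {\it good for} $\omega$ if there is a regular $G$-equivariant map $F:G^{m}\times V'\to W$, which is symmetric and of weight $\lambda$ in $(g_{1},\dots,g_{m})$, homogeneous in $v'$, and satisfies the two conditions below.
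\begin{itemize}
\item[i)] As a polynomial in $(t,t')$, the map $F(\exp tY,\exp t'Y,g_{3},\dots,g_{m};v')$ has no term of total degree less than $2D-1$.
\item[ii)] The Wronskian $\mathrm{Wr}(F)=\det(F,\partial F,\dots,\partial^{D-1}F)$ is not identically zero.
\end{itemize}
We claim that the conclusion of the lemma then holds for $\lambda$.

Write $F=\Phi(g_{1}v_{\lambda},\dots,g_{m}v_{\lambda};v')$, where $\Phi$ is equivariant, and symmetric and multilinear in its first $m$ arguments. Set
$$
\phi(v,v')=\Phi(v,\dots,v;v')\ ,\quad \Lambda=\mathrm{Vect}(Y^{j}v_{\lambda}\ ;\ 0\leqslant j<D).
$$
By i), $\Phi$ vanishes as soon as two of its arguments lie in $\Lambda$. This gives $(\mathrm{A}_{1})$. By equivariance, $\Phi$ also vanishes when two of its arguments are equal to the same vector $gv_{\lambda}$. Hence, for $v=g_{2}v_{\lambda}+\cdots+g_{m}v_{\lambda}$, we have
$$
d_{(v,v')}\phi\,(Y^{j}v_{\lambda})=m\,\Phi(Y^{j}v_{\lambda},v,\dots,v;v')=m!\,(\partial^{j}F)(1,g_{2},\dots,g_{m};v').
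$$
The function $\mathrm{Wr}(F)$ is $G$-invariant, so it is non-zero at some point with $g_{1}=1$. At such a point, the above $D$ vectors form a basis of $W$. This gives $(\mathrm{A}_{2})$ and $\dim\Lambda=D$.

{\bf Step 2.} By Lemma \ref{configurations} b), there is a positive multiple $h$ of $n$ such that $\mathcal{I}_{h\omega}\neq 0$ for every fundamental weight $\omega$. Hence $\mathcal{I}_{h\mu}\neq 0$ for every dominant weight $\mu$. Multiplying $F$ by a non-zero element $f$ of $\mathcal{I}_{h\mu}$ preserves i). It also preserves ii), because
\begin{equation}\label{eqn:wronskian}
\mathrm{Wr}(fF)=f^{D}\,\mathrm{Wr}(F).
\end{equation}
So if $\lambda$ is good for $\omega$, then so is $\lambda+h\mu$.

Any dominant weight with central character $\zeta$ can be written $\lambda_{0}+h\mu$, where $\mu$ is dominant and the coordinates of $\lambda_{0}$ in the basis of fundamental weights lie in $\{0,\dots,h-1\}$. Since $n$ divides $h$, the central character of $\lambda_{0}$ is $\zeta$. It is therefore enough to find, for each of the finitely many pairs $(\lambda_{0},\omega)$, an integer $k$ such that $\lambda_{0}+kh\omega$ is good for $\omega$. Indeed, if $k_{0}$ is the largest of these integers, the only weights left out are those for which all the coordinates of $\mu$ are less than $k_{0}$.

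{\bf Step 3.} Fix $(\lambda_{0},\omega)$, and let $X=G/P$ be as in \ref{functions}. We construct a rational map satisfying ii). By the choice of $m$ and $N$, the centre acts trivially on
$$
L=\Hom(V_{\lambda_{0}}^{\otimes m}\otimes N,W),
$$
so $L$ is a module for $\overline{G}\times\Sm$. To an equivariant rational map $s$ from $X^{m}$ to $L$, we attach the rational map
$$
\widetilde{s}(g_{1},\dots,g_{m};v')=s(g_{1}P,\dots,g_{m}P)\big(g_{1}v_{\lambda_{0}}\otimes\cdots\otimes g_{m}v_{\lambda_{0}}\otimes\nu(v')\big)
$$
from $G^{m}\times V'$ to $W$. It is equivariant, symmetric, of weight $\lambda_{0}$, and homogeneous in $v'$.

Let $\rho$ be a non-constant rational function on $X^{m}$ invariant under $\overline{G}\times\Sm$. We have $\partial\rho\neq 0$. Otherwise, since $P$ and $\exp(\Bbbk Y)$ generate $G$, the function $\rho$ would not depend on $g_{1}$, and by symmetry it would be constant.

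Take a general point $p$ of $G^{m}\times V'$. Subtracting a constant from $\rho$, we may assume that $\rho(p)=0$, while $\partial\rho(p)\neq 0$. By (F1) and Lemma \ref{configurations} a), there are equivariant rational maps $s_{0},\dots,s_{D-1}$, defined at the image of $p$, such that the vectors $\widetilde{s}_{i}(p)$ form a basis of $W$. For $a\in\Bbbk$, set
$$
s=\sum_{i=0}^{D-1}(a\rho)^{i}s_{i}.
$$
For $j<D$, the vector $\partial^{j}\widetilde{s}(p)$ is a polynomial of degree $j$ in $a$, with leading coefficient $j!\,\partial\rho(p)^{j}\,\widetilde{s}_{j}(p)$. So $\mathrm{Wr}(\widetilde{s})(p)$ is a non-zero polynomial in $a$. We fix a value of $a$ at which it does not vanish.

{\bf Step 4.} The polar divisor of $s$ is $G$-stable. By Lemma \ref{configurations} b), after taking suitable powers, there are non-zero elements $f_{1}\in\mathcal{I}_{k_{1}h\omega}$ and $f_{2}\in\mathcal{I}_{k_{2}h\omega}$ such that $f_{1}\widetilde{s}$ is regular and $f_{2}$ vanishes when $g_{1}=g_{2}$. Then
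$$
F=f_{2}^{2D-1}f_{1}\widetilde{s}
$$
is regular. It satisfies i) because $f_{2}(\exp tY,\exp t'Y,g_{3},\dots,g_{m})$ is divisible by $t-t'$, and it satisfies ii) by \eqref{eqn:wronskian}. Its weight is of the form $\lambda_{0}+kh\omega$, as required in Step 2.
\end{proof}

\subsection{}\label{forms}
For symmetric powers, we can write down an admissible pair. Let $E=\Bbbk^{n}$, with standard basis $\varepsilon_{1},\dots,\varepsilon_{n}$. For $x_{0},\dots,x_{n}\in E$, set
$$
c_{j}=(-1)^{j}\det(x_{0},\dots,\widehat{x_{j}},\dots,x_{n})\ ,\quad y_{j}=c_{j}x_{j}\ ,\quad C=c_{0}c_{1}\cdots c_{n}.
$$
The following properties are immediate.
\begin{itemize}
\item[(P1)] We have $y_{0}+\cdots+y_{n}=0$. In each variable $x_{i}$, the vector $y_{j}$ has degree $1$ and $C$ has degree $n$.
\item[(P2)] A permutation of the $x_{i}$ permutes the $c_{j}$ and the $y_{j}$, and multiplies them by its sign.
\item[(P3)] If $x_{0}=x_{1}$, then $c_{2}=\cdots=c_{n}=0$.
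\item[(P4)] If $x_{0}=\sum t_{i}\varepsilon_{i}$ and $x_{i}=\varepsilon_{i}$ for $i\geqslant 1$, then $c_{0}=1$ and $c_{i}=-t_{i}$.
\end{itemize}
Recall that a polynomial map which is homogeneous of degree $d$ in each $x_{i}$ can be written uniquely as $\Phi(x_{0}^{d},\dots,x_{n}^{d})$, with $\Phi$ multilinear on $S^{d}E$.

\begin{lemma}\label{explicit}
Let $n\geqslant 3$ and $d=na+e$, where $a,e$ are positive integers such that $d+a$ is even, $e\geqslant 4$ and $(n-1)a>2(e+n)$. Let $x\in E$ be non-zero and $\Lambda=x^{d-e-n}S^{e+n}E$. Then there is a covariant $\phi:S^{d}E\to S^{e}E$ such that $(\phi,\Lambda)$ is admissible.
\end{lemma}
\begin{proof}
Set $V=S^{d}E$ and $W=S^{e}E$. By (P1), we can define $\Phi$ and $\phi$ by
$$
\Phi(x_{0}^{d},\dots,x_{n}^{d})=C^{a}\,(y_{0}^{e}+\cdots+y_{n}^{e})\ ,\quad \phi(v)=\Phi(v,\dots,v).
$$
Since $(n+1)a+e$ is even, $\Phi$ is symmetric by (P2). By (P3), the polynomial $\Phi((x+u)^{d},(x+u')^{d},x_{2}^{d},\dots,x_{n}^{d})$ has no term of degree less than $(n-1)a$ in $(u,u')$. So $\Phi$ vanishes when two of its arguments lie in $\Lambda$, which gives $(\mathrm{A}_{1})$.

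For $v\in V$, consider the polynomial map $\gamma_{v}:z\mapsto d_{v}\phi(z^{d})$ from $E$ to $W$. Its partial derivatives of order at most $j$ at $z$ span $d_{v}\phi(z^{d-j}S^{j}E)$. Let $r_{j}$ be the dimension of this space for general $(v,z)$. As $G$ is transitive on $E\setminus\{0\}$, condition $(\mathrm{A}_{2})$ amounts to $r_{e+n}=\dim W$.

Let $v_{0}=\varepsilon_{1}^{d}+\cdots+\varepsilon_{n}^{d}$. Since $\Phi$ vanishes when a $d$-th power is repeated, we have $\phi(v_{0})=0$, and (P4) gives
$$
\gamma_{v_{0}}\Big(\sum t_{i}\varepsilon_{i}\Big)=\pm(n+1)!\,(t_{1}\cdots t_{n})^{a}\Big(\big(\sum t_{i}\varepsilon_{i}\big)^{e}+\sum(-t_{i}\varepsilon_{i})^{e}\Big).
$$
At a point where no $t_{i}$ vanishes, the derivatives of order at most $e$ span the same space as the coefficients of the last factor. This space contains the span $W'$ of the monomials other than $\varepsilon_{1}^{e},\dots,\varepsilon_{n}^{e}$. Hence $r_{e}\geqslant\dim W-n$.

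The closure of $\phi(V)$ is a $G$-stable cone. As $\phi(v_{0})=0$, it contains the image of $d_{v_{0}}\phi$, and therefore $G.W'$. Now $G.W'$ is dense in $W$, because a general form on $E^{*}$ has $n$ linearly independent zeros. So $\phi$ is dominant, and $r_{d}=\dim W$.

Finally, suppose that $r_{j}=r_{j+1}$. Then the span over $\Bbbk(V\times E)$ of the derivatives of order at most $j$ is stable under differentiation in $z$, so $r_{j}=r_{d}$. Thus the sequence $(r_{j})$ increases strictly until it reaches $\dim W$, and $r_{e+n}=\dim W$.
\end{proof}

\begin{lemma}\label{ternary}
Let $n=3$ and $d=3a-4$ with $a\geqslant 7$. Let $x\in E$ be non-zero and $\Lambda=x^{d-4}S^{4}E$. Then there is a covariant $\phi:S^{d}E\to S^{4}E^{*}$ such that $(\phi,\Lambda)$ is admissible.
\end{lemma}
\begin{proof}
For general $x_{0},\dots,x_{3}$, there are unique linear forms $z_{0},\dots,z_{3}$ on $E$ such that $z_{j}(y_{i})=4\delta_{ij}-1$. They are linear combinations, with constant coefficients, of the basis dual to $(y_{1},y_{2},y_{3})$. This basis consists of $\det(\,\cdot\,,x_{2},x_{3})/c_{0}c_{1}$ and two similar forms. So $Cz_{j}$ is polynomial in the $x_{i}$, and by (P3) it vanishes when $x_{0}=x_{1}$. Set
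$$
\Phi(x_{0}^{d},\dots,x_{3}^{d})=C^{a-4}\sum_{j}(Cz_{j})^{4}\ ,\quad \phi(v)=\Phi(v,v,v,v).
$$
The right-hand side of the first equality is symmetric, has degree $3a-4$ in each variable, and vanishes to order at least $2(a-4)+4>8$ along $x_{0}=x_{1}$. As before, this gives $(\mathrm{A}_{1})$.

In the situation of (P4), set $u_{i}=\varepsilon_{i}^{*}/t_{i}$. Then $z_{0}=u_{1}+u_{2}+u_{3}$ and $z_{j}=z_{0}-4u_{j}$ for $j\geqslant 1$. The coefficient of $u_{1}^{b_{1}}u_{2}^{b_{2}}u_{3}^{b_{3}}$ in $\sum z_{j}^{4}$ is a multinomial coefficient times
$$
1+(-3)^{b_{1}}+(-3)^{b_{2}}+(-3)^{b_{3}}\in\{84,-28,20,4\}.
$$
So all the monomials occur. Since the $1/t_{i}$ are local coordinates where no $t_{i}$ vanishes, the derivatives of order at most $4$ of $\gamma_{v_{0}}$ span $S^{4}E^{*}$ at such a point. This gives $(\mathrm{A}_{2})$.
\end{proof}

\section{Splitting off an affine space}

\subsection{}\label{towers}
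In this section, $G$ is any simple group, and $c=2(\dim G)^{2}$. We need a weak form of the known results on generic stabilizers, and include its proof.

\begin{lemma}\label{free}
Let $V$ be a $G$-module with $V^{G}=0$ and $\dim V>c$. Then the stabilizer in $G$ of a general point of $\PP(V)$ is contained in $Z$.
\end{lemma}
\begin{proof}
Suppose not. The pairs $(g,p)\in(G\setminus Z)\times\PP(V)$ with $gp=p$ then form a set of dimension at least $\dim\PP(V)$. So some $g\notin Z$ has an eigenspace of codimension at most $\dim G$ in $V$. Choose $x\in\mathfrak{g}$ such that $x'=\mathrm{Ad}(g)x-x\neq 0$. On $V$, the element $x'$ acts as $(gx-xg)g^{-1}$, which has rank at most $2\dim G$. Since $\mathfrak{g}$ has a basis consisting of conjugates of $x'$, and $V=\mathfrak{g}.V$, we get $\dim V\leqslant c$.
\end{proof}

Let us call an $H$-variety a {\it tower} if it is obtained from a point in finitely many steps, each of which consists in taking an affine bundle or a stable dense open subset.

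\begin{lemma}\label{exchange}
Let $X$ be a generically free tower and $U$ a generically free $H$-module. If $r\geqslant\dim U$, then $X\times\Af^{r}\sim_{H}U\times\Af^{\dim X+r-\dim U}$.
\end{lemma}
\begin{proof}
By (F2), we have $X\times\Af^{\dim U}\sim_{H}X\times U$. Applying (F2) at each step of the tower, we also have $X\times U\sim_{H}\Af^{\dim X}\times U$.
\end{proof}

For a faithful $G$-module $V$ and an integer $r$, consider the following property.
\begin{itemize}
\item[$(\mathrm{R}_{r})$] For $H=G$ and for $H=\Bbbk^{*}G$, there is a generically free tower $X$ such that $V\sim_{H}X\times\Af^{r}$.
\end{itemize}
By (F2), it holds as soon as a dense open subset of $V$ is an affine bundle of rank at least $r$ over a generically free tower. In both cases, the quotient of $H$ by its centre is $\overline{G}$, and a central element of $H$ acts by a scalar on each eigenspace of $Z$ in $V$.

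In the rest of this section, $V$ is faithful and $V^{G}=0$. We write $V=V_{1}\oplus V'$, where $V_{1}$ is a simple submodule of maximal dimension.

\subsection{}
If $V'$ is large, the no-name method is enough.

\begin{lemma}\label{reducible}
For each $r$, there is an integer $b$, depending only on $G$ and $r$, such that $(\mathrm{R}_{r})$ holds whenever $\dim V'>b$.
\end{lemma}
\begin{proof}
For each character $\zeta$ of $Z$, fix a $G$-module $M_{\zeta}$ of dimension at least $r$ on which $Z$ acts by $\zeta$. Let $\mu$ be the largest of their dimensions, and set $b=c+\mu\,|Z|$.

Add simple summands to $V_{1}$, if necessary, until we reach a submodule $V_{0}$ of dimension greater than $c$. Then $\dim V_{0}\leqslant c+\dim V_{1}$. So a $G$-stable complement $V''$ of $V_{0}$ has dimension greater than $\mu\,|Z|$, and some eigenspace $V''_{\zeta}$ of $Z$ has dimension greater than $\mu$.

By Lemma \ref{free}, the stabilizer in $H$ of a general point of $V_{0}$ is central. It is therefore the kernel $A$ of the action on $V_{0}$. Since $\Hom(M_{\zeta},V''_{\zeta})$ is a $\overline{G}$-module, we can apply (F1) to $H/A$. We obtain a stable dense open subset $\mathcal{O}$ of $V_{0}$ and an equivariant map from $\mathcal{O}$ to $\Hom(M_{\zeta},V''_{\zeta})$ whose values are injective. Their images form an $H$-stable subbundle of $\mathcal{O}\times V''$. Let $X$ be the quotient bundle. Then $X$ is a tower, and $\mathcal{O}\times V''$ is an affine bundle of rank at least $r$ over $X$.

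Every character of $Z$ which occurs in $V''$ still occurs in the fibres of $X$. So an element of $H$ fixing a general point of $X$ lies in $A$ and acts trivially on $V''$. Thus $X$ is generically free.
\end{proof}

\subsection{}
We now turn to the case where $V_{1}$ is large and self-dual.

\begin{lemma}\label{selfdual}
For each $r$, there is an integer $b'$, depending only on $G$ and $r$, such that $(\mathrm{R}_{r})$ holds whenever $V_{1}$ is self-dual and $\dim V_{1}>b'$.
\end{lemma}
\begin{proof}
We may fix the central character of $V_{1}$, and the sign $\epsilon=\pm1$ which gives the symmetry of its invariant bilinear form $\langle\,,\rangle$.

{\bf Step 1.} Let $\theta$ be the highest root and $X_{\theta}$ a root vector. Fix $j$ such that $(-1)^{j}=\epsilon$ and $\dim V_{j\theta}>c$, and set $W=V_{j\theta}^{*}$. The bilinear form $\langle X_{\theta}^{j}u,v\rangle$ on $V_{1}$ is symmetric. It is non-zero when the highest weight of $V_{1}$ takes a value at least $j$ on $\theta^{\vee}$, which is the case if $\dim V_{1}$ is large. It is then a highest weight vector of weight $j\theta$ in $S^{2}V_{1}^{*}$. So we have a non-zero equivariant symmetric bilinear map
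$$
\beta:V_{1}\times V_{1}\longrightarrow W.
$$
We let $H$ act on $W$ so that $\beta$ is $H$-equivariant.

Let $\xi\in W^{*}$ be non-zero. Then $W^{*}$ has a basis consisting of conjugates of $\xi$. The kernels of the corresponding bilinear forms intersect in a proper submodule of $V_{1}$, hence in $\{0\}$. It follows that
\begin{equation}\label{eqn:rank}
\mathrm{rank}(\xi\circ\beta)\geqslant\dim V_{1}/\dim W.
\end{equation}

{\bf Step 2.} We construct an equivariant family of subspaces which are isotropic for $\beta$. Fix a $G$-module $M$ with the same central character as $V_{1}$, such that $\dim M\geqslant r+\dim W$. Then $L=\Hom(M,V_{1})$ and $\Hom(S^{2}M,W)$ are $\overline{G}$-modules. Let $q$ be the dimension of the second one, $\tau$ the transcendence degree of $K=\Bbbk(\PP(W))^{G}$, and $s=2^{\tau}q+1$. These numbers do not depend on $V_{1}$.

Let $\mathcal{C}$ be the set of $\alpha\in L$ such that $\alpha(u)$ lies in the kernel of $\xi\circ\beta$ for some non-zero $u\in M$ and some non-zero $\xi\in W^{*}$. It is a closed $G$-stable cone. By \eqref{eqn:rank}, its codimension is at least
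$$
\dim V_{1}/\dim W-\dim M-\dim W,
$$
which exceeds $s$ if $\dim V_{1}$ is large. The $s$-tuples in $L$ having no non-trivial linear combination in $\mathcal{C}$ then form a non-empty open set. By Lemma \ref{free}, $\overline{G}$ acts generically freely on $\PP(W)$. So (F1) provides equivariant rational maps $\alpha_{1},\dots,\alpha_{s}$ from $\PP(W)$ to $L$ whose values at a general point form such a tuple.

Let $\alpha=a_{1}\alpha_{1}+\cdots+a_{s}\alpha_{s}$ with $a_{i}\in K$. Then $\beta\circ S^{2}\alpha$ is an equivariant rational map from $\PP(W)$ to $\Hom(S^{2}M,W)$. By (F1), its vanishing amounts to that of $q$ quadratic forms over $K$ in $a_{1},\dots,a_{s}$. These forms have a non-trivial common zero by (F5).

For this choice of $\alpha$, there is an $H$-stable dense open subset $\mathcal{O}$ of $W$ on which $\alpha$ is defined and takes its values outside $\mathcal{C}$. The images $\Lambda_{w}$ of $\alpha(w)$, for $w\in\mathcal{O}$, form an $H$-stable subbundle of rank $\dim M$ of $\mathcal{O}\times V_{1}$, and $\beta(\Lambda_{w},\Lambda_{w})=0$.

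{\bf Step 3.} Extend $\beta$ to $V$ by zero on $V'$, and set $\phi(v)=\beta(v,v)$. Consider the vector bundle over $\mathcal{O}$ with fibres $V/\Lambda_{w}$. The linear map
$$
\beta(v,\cdot\,):\Lambda_{w}\longrightarrow W
$$
depends only on the point $(w,v+\Lambda_{w})$ of this bundle. Let $X$ be the stable open subset where it is surjective.

This subset is not empty. Indeed, let $w\in\mathcal{O}$. Since $\alpha(w)\notin\mathcal{C}$, for each $\xi\neq 0$ the vectors $v$ with $\xi(\beta(v,\Lambda_{w}))=0$ form a subspace of codimension $\dim M>\dim\PP(W^{*})$. These subspaces cannot cover $V$. So $X$ is a tower.

An element of $H$ fixing a general point of $X$ is central, by Lemma \ref{free} applied to $W$. As $\Lambda_{w}\neq V_{1}$, the same characters of $Z$ occur in $V/\Lambda_{w}$ and in $V$, so this element is trivial. Thus $X$ is generically free.

Finally, let $V^{\circ}$ be the open set of those $v\in V$ such that $w=\phi(v)$ lies in $\mathcal{O}$ and $(w,v+\Lambda_{w})$ lies in $X$. The fibre of $V^{\circ}\to X$ above an arbitrary point $(w,v+\Lambda_{w})$ of $X$ is
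$$
\{v+\ell\ ;\ \ell\in\Lambda_{w}\ ,\ 2\beta(v,\ell)=w-\phi(v)\}.
$$
So $V^{\circ}$ is an affine bundle of rank $\dim M-\dim W\geqslant r$ over $X$. In particular it is not empty, hence it is dense in $V$, and $(\mathrm{R}_{r})$ follows.
\end{proof}

\section{Slices and rationality}

\subsection{}
Here is the form of the method of covariants \cite{SB} that we need.

\begin{lemma}\label{slice}
Let $G=\SL_{n}$, and let $V,W$ be faithful modules such that $\Bbbk^{*}G$ acts generically freely on $W$ and $\dim V\geqslant\dim W+n^{2}$. Suppose that there is an admissible pair $(\phi,\Lambda)$, where $\phi:V\to W$ and $\Lambda$ is a proper subspace of a simple submodule of $V$. Then $V$ has a slice $S$ which is a rational variety, $V\sim_{G}G\times S$, and the fields $\Bbbk(V)^{G}$ and $\Bbbk(\PP(V))^{G}$ are rational.
\end{lemma}
\begin{proof}
Let $\widehat{H}$ be $G$ or $G\times\Bbbk^{*}$, where $\Bbbk^{*}$ acts on $V$ by homotheties, and on $W$ in such a way that $\phi$ is equivariant. The kernel $A$ of the action on $W$ is finite and central. By (F3), there is a subvariety $\Sigma$ of $W$ such that $(\widehat{H}/A)\times\Sigma$ is open in $W$. By (F4), $\Sigma\times\Af^{n^{2}}$ is rational.

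Set $S=\phi^{-1}(\Sigma)$. By $(\mathrm{A}_{1})$, the restriction of $d_{v}\phi$ to $\Lambda$ depends only on $v+\Lambda$. By $(\mathrm{A}_{2})$, it is surjective on a dense open subset $\mathcal{O}$ of $V/\Lambda$, which is $A$-stable. The part of $S$ above $\mathcal{O}$ is therefore an $A$-equivariant affine bundle of rank $\dim\Lambda-\dim W$ over $\mathcal{O}\times\Sigma$. In particular, $S$ is not empty.

Now $\widehat{H}\times_{A}S$ is open in $V$. So $S/A$ is irreducible, and its function field is $\Bbbk(V)^{\widehat{H}}$. By the hypothesis on $\Lambda$, the actions of $A$ on $V$ and on $V/\Lambda$ have the same kernel. It follows from (F2) that $S/A$ is birational to
$$
\Sigma\times\big((V/\Lambda)/A\big)\times\Af^{\dim\Lambda-\dim W}.
$$
By (F4), this is birational to $\Sigma\times\Af^{\dim V-\dim W}$, which is rational. When $\widehat{H}=G$, the group $A$ is trivial and $G\times S$ is open in $V$, so $S$ is a slice.
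\end{proof}

\begin{theorem}\label{result}
Let $G$ be a simple algebraic group and $U$ a generically free $G$-module. Consider the faithful $G$-modules $V$ with $V^{G}=0$. If $G$ is not isomorphic to some $\SL_{n}$, consider only those which are self-dual. Then, apart from finitely many isomorphism classes, these modules have the following properties.
\begin{itemize}
\item[a)] We have $V\sim_{G}U\times\Af^{\dim V-\dim U}$. In particular, $\Bbbk(V)^{G}$ is a purely transcendental extension of $\Bbbk(U)^{G}$.
\item[b)] If $\Bbbk(U)^{G}$ is stably rational, then $\Bbbk(V)^{G}$ and $\Bbbk(\PP(V))^{G}$ are rational.
\end{itemize}
\end{theorem}
\begin{proof}
We first choose an integer $r$. The group $\Bbbk^{*}G$ is the quotient of $G\times\Bbbk^{*}$ by the graph of a character of a subgroup of $Z$. So, as $V$ varies, only finitely many groups $H$ occur in $(\mathrm{R}_{r})$.

Under the hypothesis of b), each of them has a generically free module $U_{H}$ such that $\Bbbk(U_{H})^{H}$ is rational. To see this, take one module $V$ giving rise to $H$, and let $U'$ be the sum of $\dim V$ copies of $V$. It is generically free for $H$. By (F2), applied to the two projections of $U\times U'$, the field $\Bbbk(U')^{G}$ is stably rational. As $H/G$ is a torus, this field is purely transcendental over $\Bbbk(U')^{H}$. So $\Bbbk(U')^{H}$ is stably rational, and we obtain $U_{H}$ by adding trivial summands to $U'$.

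Fix $r$ at least equal to $\dim U$ and, in case b), to all the $\dim U_{H}$. By Lemma \ref{exchange}, property $(\mathrm{R}_{r})$ implies a) and b).

Write $V=V_{1}\oplus V'$ as in \ref{towers}. By Lemma \ref{reducible}, we may assume that $\dim V'\leqslant b$. There are finitely many such modules $V'$, so we may fix $V'$. Discarding finitely many $V$, we may then assume that $\dim V_{1}$ is as large as we wish.

If $V$ is self-dual, then so is $V_{1}$, because $\dim V_{1}>\dim V'$. In this case, Lemma \ref{selfdual} gives $(\mathrm{R}_{r})$.

There remains the case $G=\SL_{n}$. Let $W$ be the space of $n\times n$ matrices, on which $\Bbbk^{*}G=\GL_{n}$ acts generically freely. By Lemma \ref{key}, the hypotheses of Lemma \ref{slice} are satisfied. This gives b), and also
$$
V\sim_{G}G\times\Af^{\dim V-\dim G}\sim_{G}W\times\Af^{\dim V-n^{2}}.
$$
Part a) follows from Lemma \ref{exchange} with $X=W$.
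\end{proof}

If $-1$ belongs to the Weyl group, every module is self-dual. In view of the results on stable rationality recalled in \ref{history}, we obtain the first of the two corollaries below.

\begin{corollary}\label{classical}
Let $G$ be one of the groups $\SL_{n}$, $\Sp_{2n}$, $\SO_{2n+1}$, $\SO_{4n}$ with $n\geqslant 2$, or $G_{2}$. For all but finitely many faithful $G$-modules $V$ with $V^{G}=0$, the fields $\Bbbk(V)^{G}$ and $\Bbbk(\PP(V))^{G}$ are rational.
\end{corollary}

\begin{corollary}\label{katsylo}
Let $G$ be a simple group. Two generically free $G$-modules of the same, sufficiently large, dimension are equivariantly birational, provided that $G=\SL_{n}$ or that both are self-dual.
\end{corollary}
\begin{proof}
Fix $U$ as in Theorem \ref{result}, and write such a module as $V\oplus\Bbbk^{k}$ with $V^{G}=0$. We show that it is equivariantly birational to the product of $U$ and an affine space. If $V$ is not one of the finitely many exceptions, this is part a) of the theorem. If it is, then $k\geqslant\dim U$ as soon as the total dimension is large, and Lemma \ref{exchange} applies with $X=V$.
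\end{proof}

\subsection{}
The covariants of \ref{forms} give an explicit bound for hypersurfaces.

\begin{theorem}\label{hypersurfaces}
Let $n\geqslant 3$. The moduli space of hypersurfaces of degree $d$ in $\PP^{n-1}$ is rational if $d$ is prime to $n$ and $d\geqslant 8n+22$. For $n=3$, it is also rational if $d\equiv 2\pmod 3$ and $d\geqslant 17$.
\end{theorem}
\begin{proof}
The function field of this space is $\Bbbk(\PP(V))^{\SL_{n}}$, where $V=S^{d}E$. There are two ways of writing $d=na+e$ with $4\leqslant e\leqslant 2n+3$, and the two values of $a$ are consecutive. Choose the one for which $d+a$ is even. We have
$$
na\geqslant 6n+19>6n+12+\frac{12}{n-1}=\frac{6n(n+1)}{n-1},
$$
so that $(n-1)a>6(n+1)\geqslant 2(e+n)$. Lemma \ref{explicit} therefore provides an admissible pair with $W=S^{e}E$.

The modules $V$ and $W$ are faithful, since $d$ and $e$ are prime to $n$. A general hypersurface of degree $e\geqslant 4$ in $\PP^{n-1}$ has no non-trivial projective automorphism (see \cite{Poonen}), so $\Bbbk^{*}G$ acts generically freely on $W$. As $d-e>6n$, we have $\Lambda\neq V$ and $\dim V\geqslant\dim W+n^{2}$. We conclude by Lemma \ref{slice}. The last assertion follows in the same way from Lemma \ref{ternary}.
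\end{proof}

\begin{remark}
Our results do not cover a large simple module which is not self-dual when $G$ is a proper quotient of $\SL_{n}$, or is of type $D_{2l+1}$ or $E_{6}$. In particular, Theorem \ref{hypersurfaces} says nothing when $d$ and $n$ have a common factor. Lemma \ref{slice} relies on (F3), which fails for these groups. Outside the case of forms, we have not made the finite set of exceptions explicit.
\end{remark}

\subsection{}\label{coadjoint}
Let us come back to the coadjoint action.

\begin{corollary}
Let $G$ be as in Corollary \ref{classical}. For all but finitely many faithful $G$-modules $V$ with $V^{G}=0$, the field of invariants of the coadjoint action of the semi-direct product $\mathfrak{q}=\mathfrak{g}\ltimes V^{*}$ is rational.
\end{corollary}
\begin{proof}
We have $\mathfrak{q}^{*}=\mathfrak{g}^{*}\times V$. The vector group $V^{*}$ acts on $\mathfrak{g}^{*}\times\{v\}$ through the translations by the annihilator of the stabilizer $\mathfrak{g}^{v}$. By Lemma \ref{free}, we may assume that $\mathfrak{g}^{v}=0$ for general $v$, so that this action is transitive. The field of invariants is then $\Bbbk(V)^{G}$, and Corollary \ref{classical} applies.
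\end{proof}

\end{document}
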